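\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{ques}{Question}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\numberwithin{equation}{section}

\begin{document}

\title{SRB measures for Sobolev and tame surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burguet proved that, for a $C^r$ surface diffeomorphism $f$, Lebesgue almost every point with upper Lyapunov exponent larger than $R(f)/r$ is in the basin of an SRB measure, where $R(f)$ is the growth rate of $\|df^n\|_\infty$. We replace $r$ by a smoothness index measured along curves, which is at least $r$ and can be much larger. The threshold drops to zero for subanalytic $C^1$ diffeomorphisms and for $C^{1+\alpha}$ diffeomorphisms definable in an o-minimal structure. In the Sobolev class $W^{r,p}$ and the Besov class $B^r_{p,\infty}$, $r>1+2/p$, it becomes $\min(R(f),R(f^{-1}))/(r-1/p)$. This value is optimal for all such $r$ and $p$: a diffeomorphism without SRB measure attains it almost everywhere in an open set.
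\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A statistical description of a diffeomorphism $f$ should say how most orbits are distributed in the long run, where ``most'' refers to the Riemannian volume $\Leb$. To an invariant probability measure $\mu$ one attaches its basin $\mathcal B(\mu)$, made of the points $x$ with $\frac1n\sum_{k<n}\delta_{f^kx}\to\mu$. One calls $\mu$ physical if $\Leb(\mathcal B(\mu))>0$.

For chaotic systems, the main source of physical measures goes back to the work of Sinai, Ruelle and Bowen on hyperbolic attractors (see \cite{You}). Let $f$ be $C^{1+}$, that is, $C^{1+\alpha}$ for some $\alpha>0$. An invariant probability measure is an SRB measure if almost every point has a positive Lyapunov exponent and the conditional measures along unstable manifolds are absolutely continuous. Viana \cite{Via} conjectured that non-zero exponents at Lebesgue typical points force the existence of such a measure. For $C^{1+}$ systems, results of this kind assume a dominated splitting \cite{ABV}, or Lyapunov regularity and recurrence \cite{CLP,BO}. Under domination the regularity can be lowered to $C^{1+\mathrm{Dini}}$ \cite{DGT}.

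On surfaces, Burguet \cite{Bur} removed these assumptions at the price of smoothness. Let $M$ be a closed Riemannian surface, and put
$$\chi(x)=\limsup_n\frac1n\log\|d_xf^n\|,\qquad \chi(\mu)=\int\chi\,d\mu,\qquad R(f)=\lim_n\frac1n\log\|df^n\|_\infty .$$
Given $\lambda_0\ge0$, let $(\mu_i)_{i\in\mathcal I}$ be the ergodic SRB measures with $\chi(\mu_i)>\lambda_0$. This family is at most countable and may be empty. Let $\Lambda=\{\chi(\mu_i),\ i\in\mathcal I\}$. We say that $f$ has the \textbf{SRB property above $\lambda_0$} when:
\begin{itemize}
\item $\chi(x)\in\Lambda$ for Lebesgue a.e. $x$ with $\chi(x)>\lambda_0$;
\item for $\lambda\in\Lambda$, Lebesgue a.e. point of $\{\chi=\lambda\}$ lies in $\bigcup_{\chi(\mu_i)=\lambda}\mathcal B(\mu_i)$;
\item for each $b>\lambda_0$, only finitely many $i$ satisfy $\chi(\mu_i)>b$.
\end{itemize}
The Main Theorem of \cite{Bur}, together with \cite{BCS1} for the last item, says that a $C^r$ diffeomorphism, $r>1$, has the SRB property above $R(f)/r$. The threshold vanishes for $r=\infty$. Buzzi, Crovisier and Sarig \cite{BCS2} gave another proof of existence in that case. Ben Ovadia and Burguet \cite{BOB} obtained a version in all dimensions, again with a positive threshold when $r$ is finite.

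We show that the relevant quantity is not the H\"older class of $f$, but the rate at which $f$ can be approximated along curves by piecewise polynomials. This rate can be excellent for maps which are not even $C^2$.

Call $f$ \textbf{tame} if near every point it can be written in $C^\infty$ charts as $G\circ H$, where $H$ is a $C^\infty$ map into an open subset of some $\R^d$, and $G$ is a $C^{1+}$ map on this subset, definable in an o-minimal expansion of the real field \cite{DM}. Every $C^\infty$ diffeomorphism is tame.

\begin{theorem}\label{tame}
A tame surface diffeomorphism has the SRB property above $0$.
\end{theorem}

For instance, the torus diffeomorphisms
$$(x,y)\mapsto\left(2x-y+a|\sin\pi x|^\tau,\ x+b\sin2\pi x\right),\qquad a\in\R,\quad |b|<\tfrac1{2\pi},\quad \tau>1,$$
are tame, because $|\cdot|^\tau$ is definable in $\R_{\exp}$. For $a\neq0$ and $1<\tau<2$, the threshold given by \cite{Bur} is $R(f)/\tau$. Next, a subanalytic $C^1$ map is locally definable in $\R_{\mathrm{an}}$, and its derivative is H\"older by the \L ojasiewicz inequality (see \cite{DM}). We obtain:

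\begin{coro}
Let $f$ be a subanalytic $C^1$ diffeomorphism of a closed analytic surface, for example a piecewise polynomial one. Then Lebesgue a.e. point of $\{\chi>0\}$ is in the basin of an ergodic SRB measure.
\end{coro}

Our second result covers the Sobolev and Besov classes in the whole range where they embed in $C^{1+}$. Set $R_*(f)=\min\left(R(f),R(f^{-1})\right)$.

\begin{theorem}\label{besov}
Let $0<p\le\infty$ and $r>1+2/p$. A surface diffeomorphism of class $B^r_{p,\infty}$, and in particular one of class $W^{r,p}$ if $p\geq 1$, has the SRB property above
$$\frac{R_*(f)}{r-1/p}.$$
\end{theorem}

The case $p=\infty$ contains Burguet's theorem, with $R_*(f)$ in place of $R(f)$. For finite $p$, that theorem and the Sobolev embedding give only $R(f)/(r-2/p)$. Thus for $W^{4,1}$ the denominator goes from $2$ to $3$.

Both theorems follow from a statement about arbitrary $C^{1+}$ diffeomorphisms. In Section \ref{curves} we define an index $s(f)\in(1,\infty]$. Roughly, it is the largest $s$ such that $f$ acts on a Besov space of curves with $s$ derivatives, however small the integrability exponent of this space.

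\begin{main}
Every $C^{1+}$ diffeomorphism $f$ of a closed surface has the SRB property above $R_*(f)/s(f)$.
\end{main}

We prove that $s(f)\ge r-1/p$ in the setting of Theorem \ref{besov}, and that $s(f)=\infty$ for tame $f$. The first bound cannot be improved. At the threshold of Theorem \ref{besov}, even the existence of an SRB measure fails.

\begin{theorem}\label{sharp}
Let $0<p\le\infty$ and $1+2/p<r<\infty$. Every closed surface carries a diffeomorphism $f$ of class $B^r_{p,\infty}$ (also $W^{r,p}$ if $1\le p<\infty$, and $C^r$ if $p=\infty$) such that:
\begin{itemize}
\item all ergodic measures are Dirac masses, so $f$ has zero entropy and no SRB measure;
\item $\chi(x)=\frac{R(f)}{r-1/p}=\frac{R_*(f)}{r-1/p}>0$ for Lebesgue a.e. $x$ in a non-empty open set.
\end{itemize}
\end{theorem}

For $p=\infty$, an example with exponent $R(f)/r$ on a set of positive measure in the basin of a saddle is announced in \cite{Bur}, and an interval example is given in \cite{Bur2}. Our method leaves the following case open.

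\begin{ques}
Does Theorem \ref{tame} hold for definable $C^1$ diffeomorphisms whose derivative is not H\"older?
\end{ques}

Here is an outline of the proof. From \cite{Bur} we take the strategy of cutting the iterates of a curve into pieces of bounded geometry, and of counting the \emph{geometric times}, at which a piece has definite length. There are three steps.
\begin{itemize}
\item We replace the $C^r$ reparametrization lemma by a dyadic stopping rule in a Besov norm, in the spirit of Birman and Solomjak \cite{BS}. The general idea of substituting approximability for smoothness is due to Yomdin \cite{Yom}.
\item We obtain SRB measures from a law of large numbers along the resulting nested partitions. Absolute continuity is proved directly, as in \cite{ABV,BOB}. Compare the case of Gibbs $u$-states in \cite[Section 11.2]{BDV}.
\item We show that definable maps act on our curves. The difficulty is that these curves are not definable and may cross the singularities of $f$ infinitely often. Lemma \ref{cross} bounds the number of crossings which matter at a given scale.
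\end{itemize}

Section \ref{curves} contains the approximation estimates and the bound on $s(f)$ for Besov maps. Geometric times are studied in Section \ref{geo}, SRB measures are built in Section \ref{srb}, and the Main Theorem is proved in Section \ref{end}. Sections \ref{definable} and \ref{example} deal with Theorems \ref{tame} and \ref{sharp}.

\section{Some approximation properties of curves}\label{curves}

\subsection{A Besov norm}
For a continuous map $u$ on a compact subset $X$ of a Euclidean space, let $E_k(u,X)=\min_P\sup_X|u-P|$, where $P$ runs over the polynomial maps of degree at most $k$. Let $\D_j$ be the set of closed dyadic subintervals of $[0,1]$ of length $2^{-j}$, and let $\D=\bigcup_{j\ge0}\D_j$. A \textbf{curve} is a $C^1$ map $\gamma$ on $[0,1]$. We write $\gamma_J$ for its composition with the increasing affine map from $[0,1]$ onto $J$.

Fix $\beta\in(0,1)$ and $q\in(0,\infty)$, and set
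$$s=1+\beta+\frac1q,\qquad m=\lfloor s\rfloor .$$
For a curve in $\R^d$ we define
$$[\gamma]=\Bigg(\sum_{J\in\D}\bigg(\frac{E_m(\gamma,J)}{|J|^{1+\beta}}\bigg)^q\Bigg)^{1/q},\qquad \|\gamma\|=\|\gamma'\|_\infty+[\gamma].$$
This is a dyadic form of the $B^s_{q,q}$ quasi-norm. It ignores additive constants, satisfies the triangle inequality up to a factor depending on $q$, and $\|A\gamma\|\le\|A\|\,\|\gamma\|$ for linear $A$. The letter $C$ denotes constants which may change from line to line and never depend on the curve.

\begin{lem}\label{basic}
Let $\gamma$ be a curve in $\R^d$.
\begin{enumerate}
\item $\sum_{J\in\D_j}[\gamma_J]^q\le2^{-j(1+\beta)q}[\gamma]^q$ for all $j$.
\item There is a polynomial $P$ of degree at most $m$ with $\|\gamma'-P'\|_\infty\le C[\gamma]$.
\item The $\beta$-H\"older constant of $\gamma'$ is at most $C\|\gamma\|$.
\item For $k\ge m$ we have $[\gamma]^q\le C_k\|\gamma'\|_\infty^q+C_k\sum_{J\in\D}\left(E_k(\gamma,J)/|J|^{1+\beta}\right)^q$.
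\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows from $[\gamma_J]^q=|J|^{(1+\beta)q}\sum_{J'\subset J}(E_m(\gamma,J')/|J'|^{1+\beta})^q$.

Let $J_0\supset J_1\supset\cdots$, with $J_j\in\D_j$, shrink to a point $t$. Let $P_j$ be a best approximation of degree $m$ to $\gamma$ on $J_j$. On $J_j$, both $P_j$ and the tangent affine map at $t$ are $o(2^{-j})$-close to $\gamma$. By Markov's inequality for polynomials, $P_j'(t)\to\gamma'(t)$. On $J_{j+1}$ we have $|P_{j+1}-P_j|\le2\cdot2^{-j(1+\beta)}[\gamma]$, hence
$$|P_{j+1}'-P_j'|\le C2^{-j\beta}[\gamma],\qquad |P_{j+1}''-P_j''|\le C2^{j(1-\beta)}[\gamma].$$
Summing, and using $|P_0''|\le C\|\gamma'\|_\infty$, we get $|\gamma'-P_j'|\le C2^{-j\beta}[\gamma]$ and $|P_j''|\le C2^{j(1-\beta)}\|\gamma\|$ on $J_j$. This gives (2). It also bounds the oscillation of $\gamma'$ on any $J\in\D$ by $C|J|^\beta\|\gamma\|$. Two points at distance at most $2^{-j}$ lie in equal or adjacent intervals of $\D_j$, so (3) follows.

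Item (4) is an inequality of Marchaud type. Let now $P_j$ be a best approximation of degree $k$ on $J_j$. Put $A_0=\|\gamma'\|_\infty$ and $A_i=E_k(\gamma,J_i)$ for $i\ge1$. By the inequalities of Markov and Taylor, a polynomial of degree $k$ bounded by $A$ on $J_i$ has $E_m(\cdot,J_j)\le CA2^{-(j-i)(m+1)}$ for $j\ge i$. Apply this to $P_0-\gamma(0)$ and to the differences $P_i-P_{i-1}$. We get
$$E_m(\gamma,J_j)\le C\sum_{i\le j}2^{-(j-i)(m+1)}A_i .$$
Fix $m'\in(s,m+1)$. Then $E_m(\gamma,J_j)^q\le C\sum_{i\le j}2^{-(j-i)m'q}A_i^q$. Multiply by $2^{j(1+\beta)q}$ and sum over $j$ and $J_j$. Each $J_i$ has $2^{j-i}$ descendants in $\D_j$. So its term $2^{i(1+\beta)q}A_i^q$ receives the coefficient $C\sum_{j\ge i}2^{-(j-i)(m'-s)q}\le C$.
\end{proof}

\subsection{Bounded curves}
Adapting the terminology of \cite{Bur}, we say that a curve $\gamma$ in $\R^2$ is \textbf{bounded} if
$$\min|\gamma'|>0,\qquad \osc\gamma'\le\tfrac1{10}\min|\gamma'|,\qquad[\gamma]\le\min|\gamma'|,$$
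where $\osc\gamma'=\max_{t,t'}|\gamma'(t)-\gamma'(t')|$. By Lemma \ref{basic}(1), if $\gamma$ is bounded then so is $\gamma_J$ for every $J\in\D$. The next lemma is our substitute for the reparametrization lemma. The range of $\kappa$ in it is not empty.

\begin{lem}\label{subdiv}
Let $1/s<\kappa\le\min(1,q)$. For every curve $u$ in $\R^2$, with $w(J)=\|u_J'\|_\infty$, we have
$$\sum_{J\in\D,\ u_J\text{ not bounded}}w(J)^\kappa\le C\|u\|^\kappa .$$
\end{lem}

\begin{proof}
We claim that there are $l\ge1$ and $c>0$ with the following property: if $\|v'\|_\infty=1$ and $[v]\le c$, then $v_J$ is bounded for all but at most $2^{l\kappa-1}$ intervals $J\in\D_l$.

Choose $l$ with $2m(200m+2)\le2^{l\kappa-1}$ and set $\Delta=100m2^{-l}$. Lemma \ref{basic}(2) gives $P$ with $\|v'-P'\|_\infty\le Cc\le1/2$. Let $Z$ be the set of complex roots of the non-zero components of $P'$. At most $2m(200m+2)$ intervals of $\D_l$ are at distance less than $\Delta$ from $Z$. Let $J$ be any other interval of $\D_l$. On $J$ we have $|P''|\le(m/\Delta)|P'|$, hence $\osc_JP'\le\frac1{99}\min_J|P'|$. Some component of $P'$ has modulus at least $1/4$ at some point of $[0,1]$. Factoring it gives $\min_J|P'|\ge\frac14\left(\frac\Delta{1+\Delta}\right)^m$. If $c$ is small compared with this number, then
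$$\osc_Jv'\le\tfrac1{10}\min_J|v'|\qquad\text{and}\qquad[v_J]\le2^{-l}c\le\min|v_J'|.$$
This proves the claim.

Let $\Sigma_j$ be the part of the sum in the statement with $J\in\D_j$. Every interval $J'$ counted in $\Sigma_{j+l}$ lies in an interval $J$ counted in $\Sigma_j$, and $w(J')\le2^{-l}w(J)$. If $[u_J]\le c\,w(J)$, the claim shows that the intervals $J'\subset J$ contribute at most $w(J)^\kappa/2$. Otherwise they contribute at most $2^lc^{-\kappa}[u_J]^\kappa$. By H\"older's inequality and Lemma \ref{basic}(1),
$$\sum_{J\in\D_j}[u_J]^\kappa\le2^{j(1-\kappa/q)}\,2^{-j(1+\beta)\kappa}[u]^\kappa=2^{j(1-\kappa s)}[u]^\kappa .$$
Thus $\Sigma_{j+l}\le\frac12\Sigma_j+C2^{j(1-\kappa s)}[u]^\kappa$. Since $\kappa s>1$ and $\Sigma_j\le2^l\|u\|^\kappa$ for $j<l$, the lemma follows by summation.
\end{proof}

\subsection{Admissible maps}
A curve $\gamma$ in $\R^d$ is \textbf{$\Gamma$-regular} if $0<\|\gamma\|<\infty$ and $|\gamma(t)-\gamma(t')|\ge\Gamma^{-1}\|\gamma\|\,|t-t'|$ for all $t,t'$. Bounded curves are $3$-regular.

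\begin{defi}
A $C^1$ map $F$ on an open set $U\subset\R^d$ is \textbf{$(\beta,q)$-admissible} if, for every $\Gamma$ and every compact $K\subset U$,
$$\|F\circ\gamma-d_{\gamma(0)}F\cdot\gamma\|=o(\|\gamma\|)\quad\text{as }\|\gamma\|\to0,$$
uniformly over the $\Gamma$-regular curves with $\gamma(0)\in K$.
\end{defi}

This is a local property. An admissible immersion $F$ sends small $\Gamma$-regular curves starting in $K$ to $\Gamma'$-regular curves of comparable norm, for some $\Gamma'$. The identity
$$G\circ F\circ\gamma-dG\,dF\cdot\gamma=\big(G\circ(F\circ\gamma)-dG\cdot(F\circ\gamma)\big)+dG\cdot(F\circ\gamma-dF\cdot\gamma)$$
then shows that $G\circ F$ is admissible whenever $G$ is.

We use the description of Besov spaces by local approximation \cite[Section 3.5.1]{Tri}. For $0<p\le\infty$ and $r>d/p$, a continuous map $F$ on $U\subset\R^d$ is locally in $B^r_{p,\infty}$ if and only if, for every compact $K\subset U$,
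\begin{equation}\label{defbesov}
\big\|x\mapsto E_{\lfloor r\rfloor}(F,B(x,\rho))\big\|_{L^p(K)}=O(\rho^r)\quad\text{as }\rho\to0 .
\end{equation}
This class contains $W^{r,p}$ if $p\ge1$ and $C^r$ if $p=\infty$. It is contained in $C^{1+}$ if $r>1+d/p$.

\begin{prop}\label{besadm}
Let $F$ satisfy \eqref{defbesov} with $r>1+d/p$. If $q\le p$ and $s<r-(d-1)/p$, then $F$ is $(\beta,q)$-admissible.
\end{prop}

\begin{proof}
Let $\gamma$ be $\Gamma$-regular, with $z=\gamma(0)$ in a fixed compact set and $L=\|\gamma\|$ small. Put $k=\lfloor r\rfloor$ and $h=F-d_zF$. On $B(z,3L)$ we have $\|dh\|\le\omega(L)$, where $\omega(L)\to0$ uniformly in $z$.

For $J\in\D_j$, let $B_J$ be the closed ball of radius $\rho=2L2^{-j}$ centred at the image under $\gamma$ of the left endpoint of $J$. It contains $\gamma(J)$ and $P_J(J)$, where $P_J$ is a best approximation of degree $m$ to $\gamma$ on $J$. Composing $P_J$ with a best approximation of degree $k$ to $h$ on $B_J$, we get
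$$E_{km}(h\circ\gamma,J)\le\omega(L)E_m(\gamma,J)+E_k(F,B_J).$$
By regularity, no point lies in more than $4\Gamma+1$ of the balls $B_J$, $J\in\D_j$. Moreover $B_J\subset B(x,2\rho)$ for $x\in B_J$. So \eqref{defbesov} bounds the $\ell^p$ norm of $(E_k(F,B_J))_{J\in\D_j}$ by $C\rho^{r-d/p}$. By H\"older's inequality,
$$\sum_{J\in\D_j}\bigg(\frac{E_k(F,B_J)}{|J|^{1+\beta}}\bigg)^q\le C2^{j(1+\beta)q}\,2^{j(1-q/p)}\rho^{(r-d/p)q}\le CL^{(r-d/p)q}\,2^{-jq\left(r-\frac{d-1}p-s\right)}.$$
This is summable in $j$. Lemma \ref{basic}(4) now gives $\|h\circ\gamma\|\le C(\omega(L)L+L^{r-d/p})=o(L)$.
\end{proof}

In particular $C^\infty$ maps are admissible for all $(\beta,q)$. We call a diffeomorphism $f$ of $M$ admissible when its expressions in $C^\infty$ charts are. By the composition rule, it suffices to check this in one pair of charts near each point, and the positive iterates of $f$ are then admissible too. We define
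$$s(f)=\sup\left\{1+\beta+\tfrac1q\ :\ f\text{ is }(\beta,q)\text{-admissible}\right\}.$$

Let $f$ be of class $B^r_{p,\infty}$ with $r>1+2/p$. If $s<r-1/p$ is close to $r-1/p$ and $\beta$ is small, then $1/q=s-1-\beta$ exceeds $1/p$. Proposition \ref{besadm} with $d=2$ therefore gives $s(f)\ge r-1/p$. Hence Theorem \ref{besov} follows from the Main Theorem. The case $p=\infty$ also shows that $s(f)>1$ for every $C^{1+}$ diffeomorphism.

\begin{rem}
Exponents $p<1$ take care of isolated singularities. Suppose that $f$ is $C^{1+\alpha}$, $0<\alpha<1$, and $C^\infty$ outside a finite set $\Sigma$, with $\|d^j_xf\|\le C_j\dist(x,\Sigma)^{1+\alpha-j}$ for $j\ge2$. Then $E_k(f,B(x,\rho))\le C_k\rho^{1+\alpha}\min(1,\rho/\dist(x,\Sigma))^{k-\alpha}$. So \eqref{defbesov} holds with $r=1+\alpha+2/p$ for every $p>0$, and $s(f)=\infty$.
\end{rem}

\section{Geometric times}\label{geo}

In Sections \ref{geo} to \ref{end}, $f$ is a $C^{1+}$ diffeomorphism of $M$ and $b>R_*(f)/s(f)$ is fixed. We choose $(\beta,q)$ for which $f$ is admissible, and $\kappa$, so that
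$$1/s<\kappa\le\min(1,q)\qquad\text{and}\qquad\kappa R_*(f)<b .$$

\subsection{Subdivision of the image of a curve}
Fix finitely many $C^\infty$ charts $\varphi_a:V_a\to\R^2$ and compact sets $K_a\subset V_a$ whose interiors cover $M$. A \textbf{piece} is a curve $\gamma$ in $M$, together with an index $a$, such that $\gamma([0,1])\subset K_a$ and $\varphi_a\circ\gamma$ is bounded. Its \textbf{size} is $|\gamma|=\|(\varphi_a\circ\gamma)'\|_\infty$. Its Riemannian speed is at most $C_0|\gamma|$, where $C_0$ depends only on the atlas.

Let $g=f^N$, where $N$ will be chosen below. Set $D=\max(2,\|dg\|_\infty)$ and $A(\gamma)=\min_t\|d_{\gamma(t)}g\|$.

\begin{lem}\label{step}
There are $C_1\geq 1$, independent of $N$, and $\epsilon=\epsilon(N)\in(0,1]$ with the following property. For every piece $\gamma$ of size at most $\epsilon$, there is a finite partition of $[0,1]$ into dyadic intervals $J$ of length at most $1/2$, such that each $(g\circ\gamma)_J$ is a piece of size $w(J)\le\epsilon$ and
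$$\sum_{w(J)<\epsilon/3}w(J)^\kappa+\frac1D\sum_{w(J)\ge\epsilon/3}w(J)^\kappa\le C_1A(\gamma)^\kappa|\gamma|^\kappa .$$
\end{lem}

\begin{proof}
For small $\epsilon$, the image of $g\circ\gamma$ lies in some $K_{a'}$, and $\|dg\|$ varies by a factor at most $2$ along $\gamma$. Put $u=\varphi_{a'}\circ g\circ\gamma$. Since $g$ is admissible, $u$ is the sum of $d(\varphi_{a'}g\varphi_a^{-1})\cdot(\varphi_a\circ\gamma)$, the derivative being taken at the initial point, and of a curve of norm $o(|\gamma|)$. Decreasing $\epsilon$, we get
$$\|u\|\le CA(\gamma)|\gamma|$$
with $C$ independent of $N$.

As $u$ is an immersion with finite norm, Lemma \ref{basic}(1) shows that $u_J$ is bounded for all sufficiently short $J\in\D$. We take the maximal dyadic intervals $J$ of length at most $1/2$ such that $u_J$ is bounded and $w(J)=\|u_J'\|_\infty\le\epsilon$.

Suppose that such a $J$ has $|J|<1/2$ and $w(J)<\epsilon/3$, and let $\hat J$ be its parent. Then $u_{\hat J}$ is not bounded. Otherwise we would have $w(\hat J)\le\frac{22}{10}w(J)<\epsilon$, against maximality. By Lemma \ref{subdiv}, the first sum is therefore at most $C\|u\|^\kappa$.

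For the second sum, $\sum_Jw(J)\le\|u\|$ and $|\gamma|\le\epsilon$ give
$$\sum_{w(J)\ge\epsilon/3}w(J)^\kappa\le3\epsilon^{\kappa-1}\|u\|\le CA(\gamma)|\gamma|^\kappa\le CD\,A(\gamma)^\kappa|\gamma|^\kappa .\qedhere$$
\end{proof}

\subsection{The geometric set}
Put $\Theta_N=\min(\|df^N\|_\infty,\|df^{-N}\|_\infty)$. Since $\frac1N\log\Theta_N\to R_*(f)$, we can fix $N$ so that
$$\theta:=\frac{Nb-\kappa\log\Theta_N-\log(2C_1)}{\log D}>0 .$$
This also fixes $g$ and $\epsilon$.

Let $\sigma$ be a piece of size at most $\epsilon$. Applying Lemma \ref{step} repeatedly, we obtain nested partitions $\mathcal P_n$ of $[0,1]$ into dyadic intervals. For $I\in\mathcal P_n$, the curve $\gamma_{n,I}=(g^n\circ\sigma)_I$ is a piece of size at most $\epsilon$. Lengths are at least halved at each step, so
\begin{equation}\label{back}
\|(g^{-j}\circ\gamma_{n,I})'\|_\infty\le C_02^{-j}\qquad\text{for }0\le j\le n .
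\end{equation}
For $t$ not a dyadic rational, let $I_n(t)$ be the interval of $\mathcal P_n$ containing $t$, and let $\gamma_n^t=\gamma_{n,I_n(t)}$. The \textbf{geometric set} of $t$ is
$$\mathcal G(t)=\{n\ge1:\ |\gamma_n^t|\ge\epsilon/3\}.$$
We write $\mathcal G_n(t)=\mathcal G(t)\cap[1,n]$.

Let $M_0$ be the set of $x$ with $|\Jac d_xf^n|\le n^2$ for all large $n$. It has full Lebesgue measure by the Borel--Cantelli lemma, because $\int|\Jac df^n|\,d\Leb=\Leb(M)$. For $v\in T_xM$ let $\chi(x,v)=\limsup_n\frac1n\log|d_xf^nv|$.

\begin{prop}\label{density}
For almost every $t$ with $\sigma(t)\in M_0$ and $\chi(\sigma(t),\sigma'(t))>b$, we have $\limsup_n\frac1n\sharp\mathcal G_n(t)\ge\theta$.
\end{prop}

\begin{proof}
The weight $W_n(t)=D^{-\sharp\mathcal G_n(t)}\prod_{k<n}A(\gamma_k^t)^{-\kappa}$ is constant on each $I\in\mathcal P_n$. By Lemma \ref{step} and induction,
$$\sum_{I\in\mathcal P_n}W_n(I)\,|\gamma_{n,I}|^\kappa\le C_1^n .$$
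On $I$ we have $|(g^n\circ\sigma)'|\le C_0|\gamma_{n,I}|/|I|\le C_0|\gamma_{n,I}|^\kappa/|I|$. Hence
$$\int_0^1|(g^n\circ\sigma)'(t)|\,W_n(t)\,dt\le C_0C_1^n .$$
By Borel--Cantelli, for almost every $t$ the integrand is at most $(2C_1)^n$ for all large $n$.

In dimension two, $\|L\|=|\det L|\,\|L^{-1}\|$ for every invertible linear map $L$. So for $x=\sigma(t)\in M_0$ and large $n$,
$$\prod_{k<n}A(\gamma_k^t)\le\prod_{k<n}\|d_{g^kx}g\|\le(nN)^2\,\Theta_N^n .$$
Taking logarithms, we find
$$\sharp\mathcal G_n(t)\log D\ge\log|(g^n\circ\sigma)'(t)|-n\kappa\log\Theta_N-n\log(2C_1)-o(n).$$
The upper limit defining $\chi(x,v)$ is unchanged along multiples of $N$. So the first term on the right exceeds $nNb$ for infinitely many $n$.
\end{proof}

\section{Existence of SRB measures}\label{srb}

\subsection{Pesin theory}
We use the following classical facts about $C^{1+}$ surface diffeomorphisms. Let $W^u(y)$ be the set of $z$ with $\limsup_n\frac1n\log d(f^{-n}y,f^{-n}z)<0$.

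\begin{itemize}
\item[(P1)] For every invariant measure, almost every $y$ is Lyapunov regular, with exponents $\chi_1(y)\ge\chi_2(y)$. The set $W^u(y)$ is an injectively immersed $C^1$ manifold, tangent at $y$ to the sum $E^u(y)$ of the Oseledets spaces with positive exponent. Almost every point with $\chi_2>0$ is one of the countably many hyperbolic periodic sources \cite{Rue,BP}.

\item[(P2)] There are at most countably many ergodic SRB measures $\mu_i$. They satisfy $\chi_1>0>\chi_2$, and every SRB measure is a convex combination of them. Here hyperbolicity comes from the entropy formula \cite{LS} and Ruelle's inequality for $f^{-1}$; for the rest see \cite{Led}.

\item[(P3)] Each $\mu_i$ is carried by countably many compact Pesin blocks $K_{i,l}\subset\mathcal B(\mu_i)$, made of regular points with the exponents of $\mu_i$. On each block, the local stable curves $W^s_{loc}(y)$ are transverse to $E^u(y)$ and vary continuously in the $C^1$ topology. Near a point of the block, consider the holonomy along these leaves between two curves from a $C^{1+\beta}$-bounded, uniformly transverse family. It is absolutely continuous, and its Jacobian is uniformly bounded away from $0$ and $\infty$ (\cite[Section 8.6]{BP}, \cite{PS}).

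\item[(P4)] The invariant Borel set
$$S_i=\bigcup_{n\in\mathbb Z}\ \bigcup_l\ \bigcup_{y\in K_{i,l}}f^nW^s_{loc}(y)\ \subset\ \mathcal B(\mu_i)$$
has positive Lebesgue measure \cite{PS}. Every $x\in S_i$ satisfies $\chi(x)=\chi(\mu_i)$ (\cite[Theorem 4.1]{Rue}; see also \cite[Section 6.2]{Bur}).
\end{itemize}

\subsection{A law of large numbers}
Let $\K$ be the $C^1$ closure of the set of pieces with size in $[\epsilon/3,\epsilon]$. By Lemma \ref{basic}(3), it is compact and bounded in $C^{1+\beta}$. Its elements are embeddings. Consider the compact subset
$$\K^u=\left\{\gamma\in\K:\ \|(g^{-j}\circ\gamma)'\|_\infty\le C_02^{-j}\text{ for all }j\ge0\right\}.$$
For a finite measure $\pi$ on $\K$, we put $\nu_\pi=\int\gamma_*\Leb_{[0,1]}\,d\pi(\gamma)$. Given a piece $\sigma$ of size at most $\epsilon$, let
$$\pi_n^t=\frac1n\sum_{k\in\mathcal G_n(t)}\delta_{\gamma_k^t},\qquad\mu_n^t=\frac1{nN}\sum_{j=1}^{nN}\delta_{f^j\sigma(t)} .$$

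\begin{lem}\label{lln}
For almost every $t$, every weak-$*$ limit point $(\pi,\mu)$ of $(\pi_n^t,\mu_n^t)$ has the following properties: $\pi$ is carried by $\K^u$, $\mu$ is $f$-invariant, and $\nu_\pi\le N\mu$.
\end{lem}

\begin{proof}
The first property follows from \eqref{back}, and the second is clear. For a Lipschitz function $\phi$ on $M$, set
$$X_k(t)=\mathbf 1_{k\in\mathcal G(t)}\left(\phi(g^k\sigma(t))-\int_0^1\phi(\gamma_k^t(\tau))\,d\tau\right).$$
The function $X_k$ has zero mean on each interval of $\mathcal P_k$. By \eqref{back}, its oscillation on each interval of $\mathcal P_{k+j}$ is at most $C2^{-j}$. Therefore $|\int X_kX_{k+j}|\le C2^{-j}$, and $\int(X_1+\dots+X_n)^2\le Cn$. By Borel--Cantelli, $\frac1n\sum_{k\le n}X_k\to0$ almost everywhere along the squares. Since the $X_k$ are uniformly bounded, this holds along all integers.

Apply this to a countable dense set of Lipschitz functions. For almost every $t$ and every continuous $\phi\ge0$, we get along the chosen subsequence
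$$\int\phi\,d\nu_\pi=\lim\frac1n\sum_{k\in\mathcal G_n(t)}\phi(g^k\sigma(t))\le N\int\phi\,d\mu .\qedhere$$
\end{proof}

\subsection{Building SRB measures}

\begin{prop}\label{key}
Let $\pi\ne0$ be a finite measure on $\K^u$ with $\nu_\pi\le N\mu$ for some $f$-invariant probability measure $\mu$. Then there are an ergodic SRB measure $\mu_i$, an open set $\mathcal U\subset\K$ with $\pi(\mathcal U)>0$, and $c>0$, such that $\Leb_{[0,1]}(\gamma^{-1}S_i)\ge c$ for all $\gamma\in\mathcal U$.
\end{prop}

\begin{proof}
Let $\gamma\in\K^u$. Its image lies in $W^u(\gamma(\tau))$ for every $\tau$, and $\gamma'(\tau)\in E^u(\gamma(\tau))$ when $\gamma(\tau)$ is regular. Moreover $\nu_\pi$ has no atoms and $\nu_\pi\ll\mu$. By (P1), $\nu_\pi$ is thus carried by an invariant Borel set $Y$ of regular points $y$ such that $\chi_1(y)>0\ge\chi_2(y)$ and $W^u(y)$ is an immersed curve.

Call a Borel set $Z\subset Y$ \emph{thin} if $\mathcal H^1(Z\cap W^u(y))=0$ for all $y\in Y$, where $\mathcal H^1$ is the one-dimensional Hausdorff measure. A curve of $\K^u$ which meets $Y$ lies in such an unstable curve, so $\nu_\pi$ vanishes on thin sets. Thin sets are stable under countable unions and under $f^{\pm1}$. Hence there is an invariant thin set $Z$ whose $\mu$-measure is maximal among thin sets. The measure $\tilde\mu=\mu|_{Y\setminus Z}$ is invariant, vanishes on thin sets, and satisfies $\nu_\pi\le N\tilde\mu$. In particular $\tilde\mu\neq0$.

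We check that $\tilde\mu$, once normalized, is an SRB measure. Let $\xi$ be a measurable partition subordinate to $W^u$, with conditional measures $\tilde\mu_y^\xi$. After discarding a null set, each atom lies in an unstable curve and contains an open arc of it. So each unstable curve contains at most countably many atoms. Let
$$Z'=\Big\{y:\ \limsup_{\rho\to0}\tilde\mu_y^\xi(B(y,\rho))/\rho=\infty\Big\}.$$
For any finite measure, the points of infinite upper one-dimensional density form an $\mathcal H^1$-null set, and outside this set the measure is absolutely continuous with respect to $\mathcal H^1$ \cite[Theorem 6.9]{Mat}. By the first assertion, $Z'$ is thin up to a $\tilde\mu$-null set, so $\tilde\mu(Z')=0$. By the second, $\tilde\mu_y^\xi\ll\mathcal H^1$ for almost every $y$, as required.

By (P2) and (P3), $\nu_\pi$ is carried by the union of the blocks $K_{i,l}$. So there are $\gamma_0$ in the support of $\pi$ and $i,l$ such that $T=\gamma_0^{-1}K_{i,l}$ has positive measure. At the points of $T$, the curve $\gamma_0$ is tangent to $E^u$. Let $T'$ be the intersection of $T$ with a short interval around one of its density points in $(0,1)$. The leaves $W^s_{loc}(\gamma_0(\tau))$, $\tau\in T'$, cross all the curves of a small neighbourhood $\mathcal U$ of $\gamma_0$ uniformly transversally. These leaves lie in $S_i$, and the Jacobian bound in (P3) provides $c$.
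\end{proof}

\section{End of the proof of the Main Theorem}\label{end}

\subsection{The basins}

\begin{lem}\label{choice}
Let $B\subset\{\chi>b\}$ be a Borel set of positive Lebesgue measure. There are a piece $\sigma$ of size at most $\epsilon$ and a parameter $t\in\sigma^{-1}B$ such that:
\begin{itemize}
\item the proportion of $\sigma^{-1}B$ in $I_n(t)$ tends to $1$;
\item some limit point $(\pi,\mu)$ of $(\pi_n^t,\mu_n^t)$ satisfies the conclusion of Lemma \ref{lln} and $\pi(\K)\ge\theta$.
\end{itemize}
\end{lem}

\begin{proof}
For the coordinate vector fields $e_1,e_2$ of a chart, $\chi(x)=\max(\chi(x,e_1),\chi(x,e_2))$. By Fubini's theorem, there is a short horizontal or vertical segment $\sigma$ in one of the sets $K_a$ such that $\sigma(t)\in B\cap M_0$ and $\chi(\sigma(t),\sigma'(t))>b$ for a set of $t$ of positive measure. With its affine parametrization, $\sigma$ is a piece. Almost every $t$ in this set is suitable, by Lebesgue's density theorem, Proposition \ref{density} and Lemma \ref{lln}.
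\end{proof}

Suppose that $B=\{\chi>b\}\setminus\bigcup_iS_i$ has positive Lebesgue measure. Take $\sigma,t,\pi$ from Lemma \ref{choice}, and then $i,\mathcal U,c$ from Proposition \ref{key}. Since $\mathcal U$ is open and $\pi(\mathcal U)>0$, we have $\gamma_n^t\in\mathcal U$ for infinitely many $n$. As $S_i$ is invariant, the proportion of $\sigma^{-1}S_i$ in $I_n(t)$ is at least $c$ for these $n$. This contradicts the first item of Lemma \ref{choice}.

Now let $b$ decrease to $R_*(f)/s(f)$. We find that Lebesgue a.e. $x$ with $\chi(x)>R_*(f)/s(f)$ belongs to some $S_i$. By (P4), such a point lies in $\mathcal B(\mu_i)$ and $\chi(x)=\chi(\mu_i)$. This gives the first two items of the SRB property.

\subsection{Finiteness}
Suppose that infinitely many $\mu_i$ satisfy $\chi(\mu_i)>b$. For each of them apply Lemma \ref{choice} to $B=S_i$. Since $\sigma(t)\in\mathcal B(\mu_i)$, we obtain a measure $\pi_i$ on $\K^u$, of mass in $[\theta,1]$, with $\nu_{\pi_i}\le N\mu_i$. The objects $N$, $\theta$ and $\K^u$ do not depend on $i$.

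Along a subsequence, $(\pi_i,\mu_i)$ converges to a pair $(\pi,\mu)$ with $\pi\neq0$ and $\nu_\pi\le N\mu$. Proposition \ref{key} gives an index $j$, an open set $\mathcal U$ and $c>0$. For large $i$ in the subsequence,
$$N\mu_i(S_j)\ge\nu_{\pi_i}(S_j)\ge c\,\pi_i(\mathcal U)>0 .$$
As $S_j\subset\mathcal B(\mu_j)$ and $\mu_i$ is ergodic, this forces $\mu_i=\mu_j$ for all these $i$, a contradiction. The Main Theorem is proved, and with it Theorem \ref{besov}. \qed

\section{Definable maps}\label{definable}

Fix an o-minimal expansion of the real field. The purpose of this section is to prove:

\begin{prop}\label{defadm}
Let $0<\alpha\le1$. A definable $C^{1+\alpha}$ map on an open subset of $\R^d$ is $(\beta,q)$-admissible for all $\beta\in(0,\alpha)$ and all $q>0$.
\end{prop}

Theorem \ref{tame} follows. Indeed, in a local expression $G\circ H$ of a tame diffeomorphism, we may replace $H$ by the immersion $(\mathrm{id},H)$. The composition rule then shows that $f$ is $(\beta,q)$-admissible for some $\beta$ and all $q$. Thus $s(f)=\infty$, and the Main Theorem applies.

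We use the monotonicity theorem, $C^k$ cell decomposition and uniform finiteness in definable families \cite{DM}. We also use the following theorem of Kurdyka and Parusi\'nski \cite[Section 1]{KP}.
\begin{itemize}
\item[(KP)] For every definable family of subsets of $\R^d$, there is $C$ such that each member of the family is a union of at most $C$ sets with the following property: any two points $x,x'$ of the set are joined within it by a piecewise $C^1$ arc of length at most $C|x-x'|$.
\end{itemize}

In the next two lemmas, $h$ is a $C^1$ map on $\R^d$ which belongs to a fixed definable family and satisfies
\begin{equation}\label{norm}
\|d_xh\|\le1,\qquad\|d_xh-d_{x'}h\|\le|x-x'|^\alpha .
\end{equation}
Constants may depend on the family, but not on $h$.

\subsection{Counting the crossings}
Along a polynomial curve $P$, or along any translate $P+x$, the map $h$ has boundedly many singular points. The next lemma says that this remains true, at a given scale and accuracy, when the translation drifts slowly. The drift need not be definable.

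\begin{lem}\label{cross}
For every $k\ge m$ there is $C_2\ge1$ with the following property. Let $P$ be a polynomial curve of degree at most $m$ with $|P'|\le2$ on a compact interval $I$. Let $\ell,\delta\in(0,1]$ and $Q=\delta^{-1/k}$. For $[t,t+\ell]\subset I$ and $x\in\R^d$, put
$$e(t,x)=E_k\big(h\circ(P+x),[t,t+\ell]\big).$$
If $c:I\to\R^d$ has Lipschitz constant at most $\delta\ell^{-\alpha}/(C_2Q)$, then $T=\{t:\ e(t,c(t))>\delta\ell\}$ is covered by at most $C_2$ intervals of length $C_2Q\ell$.
\end{lem}

\begin{proof}
\emph{First step: a fixed translation.} Let $u_x=h\circ(P+x)$. Call a point of $I$ ordinary if it has a neighbourhood in $\R$, contained in $I$, on which $u_x$ is $C^{k+2}$ and every component of every derivative of order at most $k+2$ has constant sign ($-$, $0$ or $+$). Let $Z_x$ be the set of the other points of $I$. It is finite and depends definably on $(x,h,P,I)$, so its cardinality is uniformly bounded. We list it, with repetitions if necessary, as $a_1(x)\le\dots\le a_n(x)$. The functions $a_i$ belong to a fixed definable family.

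For $0\le j\le k$ we have
$$|u_x^{(j+1)}(t)|\le C\dist(t,Z_x)^{-j}.$$
This is a standard induction (compare \cite{Gro}). The case $j=0$ is \eqref{norm}. For $j\ge1$, let $\Delta=\dist(t,Z_x)$ and let $v$ be a component of $u_x^{(j)}$. On $[t-\Delta/2,t+\Delta/2]$ we have $|v|\le C\Delta^{1-j}$, and $v'$ is monotone with constant sign. So $|v'|\ge|v'(t)|$ on one half of this interval, whence $|v'(t)|\le C\Delta^{-j}$.

By Taylor's formula, $e(t,x)\le C\ell(\ell/\Delta)^k$ when $\Delta\ge2\ell$. Therefore, with $W=CQ\ell$,
\begin{equation}\label{near}
e(t,x)>\delta\ell/2\ \Longrightarrow\ |a_i(x)-t|\le W\text{ for some }i .
\end{equation}

\emph{Second step: nearby translations.} By \eqref{norm}, the oscillation of $u_x-u_{x'}$ on $[t,t+\ell]$ is at most $2\ell^\alpha|x-x'|$. Hence $|e(t,x)-e(t,x')|\le2\ell^\alpha|x-x'|$. Set $\rho=\delta\ell^{1-\alpha}/4$ and fix $t\in T$. Then \eqref{near} applies to every $x\in B(c(t),\rho)$.

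Let $O_i$ be the open set of points near which $a_i$ is $C^1$. Its complement has measure zero. So one of the sets
$$\Omega_i=\{x\in B(c(t),\rho)\cap O_i:\ |a_i(x)-t|\le W\}$$
has volume at least $\rho^d/C$. Its intersection with a line parallel to an axis consists of boundedly many points and intervals on which $a_i$ is monotone. By Fubini's theorem, $\int_{\Omega_i}|\nabla a_i|\le CW\rho^{d-1}$. Thus, for a suitable constant $C_3$, there are an index $i=i(t)$ and a point $x(t)$ with
$$|x(t)-c(t)|\le\rho,\qquad|a_i(x(t))-t|\le W,\qquad x(t)\in O_i':=\{x\in O_i:\ |\nabla a_i(x)|\le C_3W/\rho\}.$$

\emph{Last step: Lipschitz pieces.} The sets $O_i'$ do not depend on $t$, and they belong to a fixed definable family. By (KP), each is a union of boundedly many sets on which $a_i$ is $CW/\rho$-Lipschitz. Suppose that $t,t'\in T$ have the same index $i$ and that $x(t),x(t')$ lie in the same such set. Then
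$$|t-t'|\le2W+\frac{CW}\rho\Big(2\rho+\mathrm{Lip}(c)|t-t'|\Big).$$
Since $W/\rho\le CQ\ell^\alpha/\delta$, the coefficient of $|t-t'|$ on the right is at most $1/2$ when $C_2$ is large. Hence $|t-t'|\le CW$, and the lemma follows.
\end{proof}

\subsection{Summation over the scales}

\begin{lem}\label{sum}
Let $\beta<\alpha$. There is $C$ such that $\|h\circ\gamma\|\le C$ for all curves with $\|\gamma\|\le1$.
\end{lem}

\begin{proof}
Choose $k\ge m$ with $s(1+q)/k<(\alpha-\beta)q$. Fix $j$, put $\ell=2^{-j}$, and for $J\in\D_j$ let
$$X(J)=\ell^{-1}\max\big(0,\ E_k(h\circ\gamma,J)-E_m(\gamma,J)\big).$$
Linearizing $h$ at a point of $\gamma(J)$ gives $X(J)\le\ell^\alpha$. We claim that for $0<\delta\le\ell^\alpha$ and $Q=\delta^{-1/k}$,
\begin{equation}\label{count}
\sharp\{J\in\D_j:\ X(J)>3\delta\}\le CQ^{1+q}(\ell^\alpha/\delta)^q .
\end{equation}

Set $\eta=\delta\ell^{-\alpha}/(C_2Q)\le1$. Call $I\in\D$ \emph{rough} if no polynomial $P$ of degree at most $m$ satisfies $|\gamma'-P'|\le\eta$ on $I$. By Lemma \ref{basic}(2), a rough interval has $[\gamma_I]/|I|\ge\eta/C$. By Lemma \ref{basic}(1), $\sum_{I\in\D}([\gamma_I]/|I|)^q\le C$. So there are at most $C\eta^{-q}$ rough intervals. A maximal non-rough interval is $[0,1]$ or a child of a rough one, so their number is also at most $C\eta^{-q}$.

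Let $I$ be a maximal non-rough interval, with polynomial $P$, and let $c=\gamma-P$. Then $|P'|\le2$ and $c$ is $\eta$-Lipschitz on $I$. For $J=[t,t+\ell]\subset I$ and $\tau\in J$, \eqref{norm} gives
$$\big|h(\gamma(\tau))-h(P(\tau)+c(t))-d_{\gamma(t)}h\,(c(\tau)-c(t))\big|\le(2\ell)^\alpha\eta\ell\le2\delta\ell .$$
Since $E_k(c,J)\le E_m(\gamma,J)$, we deduce that
$$E_k(h\circ\gamma,J)\le e(t,c(t))+E_m(\gamma,J)+2\delta\ell .$$
Thus $X(J)>3\delta$ implies $e(t,c(t))>\delta\ell$. By Lemma \ref{cross}, this happens for at most $CQ$ intervals $J\subset I$ of $\D_j$. Every $J\in\D_j$ is rough or lies in a maximal non-rough interval. The total is therefore at most $CQ\eta^{-q}$, which is \eqref{count}.

Apply \eqref{count} to the numbers $\delta=2^{-i}\ell^\alpha$, $i\ge0$, which are at least $\ell^s$. There are at most $sj+1$ of them, and for each $Q\le\ell^{-s/k}$. The intervals not counted in this way have $X(J)\le6\ell^s$. Hence
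$$\sum_{J\in\D_j}\bigg(\frac{X(J)}{\ell^\beta}\bigg)^q\le C(j+1)\,\ell^{(\alpha-\beta)q-s(1+q)/k}+C\ell^q .$$
By the choice of $k$, this is summable in $j$. So $\sum_{J\in\D}(E_k(h\circ\gamma,J)/|J|^{1+\beta})^q\le C$, and Lemma \ref{basic}(4) concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{defadm}]
Let $G$ be the given map. Let $\zeta$ be a semialgebraic $C^2$ function equal to $1$ on $B(0,1)$ and to $0$ outside $B(0,2)$. The maps
$$h(x)=\lambda\,\zeta(x)\big(G(z+Lx)-G(z)-L\,d_zG\cdot x\big)$$
form a definable family with parameters $(z,L,\lambda)$. If $z$ lies in a compact set $K$, $L$ is small and $\lambda^{-1}=C_KL^{1+\alpha}$ with $C_K$ large, then $h$ satisfies \eqref{norm}. For a curve $\gamma$ with $\gamma(0)=z$ and $\|\gamma\|=L$, Lemma \ref{sum} yields
$$\|G\circ\gamma-d_zG\cdot\gamma\|=\lambda^{-1}\left\|h\circ\frac{\gamma-z}L\right\|\le CL^{1+\alpha}=o(L).\qedhere$$
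\end{proof}

\section{Positive exponent without SRB measure}\label{example}

We prove Theorem \ref{sharp}. In this section $s=r-1/p>1$. Small oscillations near a homoclinic tangency are a classical source of examples in finite smoothness \cite{Buz,Bur2}, and wandering domains with longer and longer passages near a saddle appear in \cite{CV}. Here all the oscillations push towards the outside of a homoclinic loop, which prevents any new recurrence.

\subsection{The unperturbed map}
Fix a $C^\infty$ vector field $X$ on $M$, vanishing outside an open disc, with the following phase portrait in this disc.
\begin{itemize}
\item The only recurrent points are a saddle $0$, a sink, and a source whose exponents are less than $1$.
\item In a chart containing $[-2,2]^2$ we have $X(x,y)=(x,-2y)$.
\item The orbit of $(1,0)$ reaches $(0,1)$ at an integer time $k$, forming a homoclinic loop around the source. The orbit of $(-1,0)$ tends to the sink.
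\end{itemize}
Let $\Phi$ be its time-one map, and let $B$ be the open ball of small radius $\delta$ around $(1,0)$. A $\Phi$-orbit starting in $B$ at height $y\le0$ never returns to $B$, since it tends to the saddle or to the sink. One starting at height $y>0$ can return only at heights in $(0,Cy^2]$, since $x^2y$ is constant along the flow in the square.

Let $c=1/128$ and $A(1+\xi,y)=(y,1-c\xi)$. The germ of $\Phi^{-k}\circ A$ at $(1,0)$ fixes this point and preserves the horizontal axis. Its derivative is triangular with positive diagonal. It extends to a $C^\infty$ diffeomorphism $\Psi$ supported in $B$, which preserves the axis and its two sides, and whose Lipschitz constant is bounded independently of $\delta$. To see this, write the linear part as the time-one map of a triangular linear field and cut this field off at scale $\delta$. Then cut off the remaining germ, which is tangent to the identity, at a much smaller scale.

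We shall take
$$f=\Phi\circ\Psi\circ H,\qquad H(1+\xi,y)=(1+\xi,\ y+v(\xi,y)),$$
where $v\le0$, $\|dv\|_\infty\le1/2$, and $H$ is supported in a very small neighbourhood of $(1,0)$.

Suppose that a point of $B$ of height $y$ returns to $B$ under $f$. Then $y>0$, and the new height is at most $Cy^2\le y/2$, provided $\delta$ is small. So $B$ contains no recurrent point. Since $f=\Phi$ outside $B$, every $f$-invariant measure is $\Phi$-invariant. The ergodic ones are thus the Dirac masses at the zeros of $X$. Now $R(f)$ is the maximum of the top exponent over ergodic measures \cite{Sch}. Hence $R(f)=1$ and $R(f^{-1})\ge2$, so that $R_*(f)=1$.

\subsection{The perturbation}
Let $\zeta\ge0$ be a $C^\infty$ function equal to $1$ on $[-2,-1]\times[-1,1]$ and supported in $[-\frac52,-\frac34]\times[-2,2]$. Set
$$T_n=2^n,\qquad\ell_n=\left(2^ne^{-T_n}\right)^{1/s},\qquad G_n(\xi)=-4^{-n-1}\left(\frac32+\frac14\sin\frac\xi{\ell_n}\right),$$
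$$v=\sum_{n\ge n_0}v_n,\qquad v_n(\xi,y)=e^{-T_n}G_n(\xi)\,\zeta(4^n\xi,y/\ell_n).$$
The supports of the $v_n$ are disjoint. For large $n_0$ we have $\ell_n\le4^{-n}$, so
\begin{equation}\label{der}
\|d^jv_n\|_\infty\le C_j2^{-n}\ell_n^{s-j}\qquad(j\ge0).
\end{equation}
In particular $v$ has the properties required above.

The difference $f-\Phi\circ\Psi$ is, in charts, a sum of terms $\tilde v_n$ with the same supports as the $v_n$. Each $\tilde v_n$ is the product of $v_n$ and of a map whose $j$-th derivative is $O(\ell_n^{-j})$, so it also satisfies \eqref{der}. Therefore, for $\rho\leq 1$,
$$E_{\lfloor r\rfloor}(\tilde v_n,B(x,\rho))\le C2^{-n}\ell_n^s\min(1,\rho/\ell_n)^{\lfloor r\rfloor+1},$$
and the left side vanishes outside a set of area $C\max(\ell_n,\rho)$. Since $s+1/p=r$, its $L^p$ norm is at most $C2^{-n}\rho^r$. Summing over $n$ gives \eqref{defbesov}, so $f$ is of class $B^r_{p,\infty}$.

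For $p\ge1$, the $W^{j,p}$ norm of $\tilde v_n$ is at most $C_j2^{-n}\ell_n^{r-j}$. By interpolation, its $W^{r,p}$ norm, or its $C^r$ norm if $p=\infty$, is at most $C2^{-n}$. So $f$ belongs to these classes as well.

\subsection{The exponent}
Let $J_n=[-2\cdot4^{-n},-4^{-n}]$. For $n\ge n_0$, consider a point
$$z_n=\left(1+\xi_n,\ e^{-T_n}(1-c\xi_{n-1})\right),\qquad\xi_{n-1}\in J_{n-1},\quad\xi_n\in J_n .$$
Its height is at most $2e^{-T_n}\le\ell_n$, so $v=e^{-T_n}G_n(\xi_n)$ at this point. The map $f^k$ acts on it as $A\circ H$, and the next $T_n$ iterates are linear. Using $T_{n+1}=2T_n$, we find that $f^{k+T_n}z_n=z_{n+1}$, where
\begin{equation}\label{rec}
\xi_{n+1}=G_n(\xi_n)-c\,\xi_{n-1}.
\end{equation}
Since $0\le-c\xi_{n-1}\le4^{-n-2}$, we have $\xi_{n+1}\in J_{n+1}$, and the process continues for ever.

Let $U$ be the interior of the rectangle formed by the points $z_{n_0}$. By \eqref{rec}, the map $(\xi_{n_0-1},\xi_{n_0})\mapsto(\xi_{n-1},\xi_n)$ is injective with Jacobian $c^{n-n_0}$. The pairs $(\xi_{n-1},\xi_n)\in[-1,0]^2$ with $|\cos(\xi_n/\ell_n)|\le c^{2n}$ form a set of area $O(c^{2n})$. The corresponding points of $U$ thus have measure $O(c^n)$. By Borel--Cantelli, for almost every point of $U$ there is $n_1$ such that
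$$|G_n'(\xi_n)|\ge4^{-n-2}c^{2n}/\ell_n\ge2\qquad\text{for all }n\ge n_1 .$$

Differentiate \eqref{rec}, starting from the horizontal vector $(\dot\xi_{n_1-1},\dot\xi_{n_1})=(0,1)$ at $z_{n_1}$. By induction,
$$|\dot\xi_{n+1}|\ge\tfrac12|G_n'(\xi_n)|\,|\dot\xi_n|\ge|\dot\xi_n| .$$
As $-\log\ell_n=2^n/s-O(n)$, this gives $\log|\dot\xi_n|\ge2^n/s-O(n^2)$. The orbit reaches $z_n$ at time $2^n+O(n)$. Hence $\chi\ge1/s$ almost everywhere in $U$. On the other hand $f$ has no SRB measure, so Theorem \ref{besov} gives $\chi\le1/s$ almost everywhere. This proves Theorem \ref{sharp}. \qed

\end{document}
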